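\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{exem}[theo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Ine}{\mathrm{Ine}}

\title[Dynamical degrees of space Cremona transformations]{On the dynamical degrees of space Cremona transformations and the inertia group of a cubic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The dynamical degree of a plane Cremona transformation is $1$, a Pisot number or a Salem number. We show that all large powers of any Perron number $>1$ are dynamical degrees of birational maps of $\p^3$, and of rational maps of $\p^2$.

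We then prescribe both dynamical degrees of a birational map of $\p^3$. When the degrees of the iterates satisfy linear recurrences, log-concavity and the inequality of Truong and Dang--Favre are the only constraints, up to powers and to the cases of equality. The transformations can be chosen to fix every point of a given smooth cubic surface.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\C$. Following Gizatullin \cite{Giz}, the \emph{inertia group} $\Ine(S)$ of an irreducible hypersurface $S\subset\p^m$ consists of the elements of $\Bir(\p^m)$ that fix a general point of $S$. The \emph{dynamical degree} of a dominant rational self-map $f$ of $\p^m$ is
\[\lambda_1(f)=\lim_{n\to\infty}\deg(f^n)^{1/n};\]
it is invariant under birational conjugation. An element $f\in\Bir(\p^3)$ has one other non-trivial dynamical degree, namely $\lambda_2(f)=\lambda_1(f^{-1})$.

By means of a linear recursion on degrees and multiplicities, Blanc proved that the inertia group of a smooth plane cubic contains large free products \cite{B1}. He then used the inertia groups of cubic hypersurfaces to obtain maps with $\lambda_1>1$ in every dimension \cite{B2}. This leads to the question of which numbers are dynamical degrees, in these groups or in the whole Cremona group.

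For birational maps of the plane, only $1$, Pisot numbers and Salem numbers occur \cite{DiF}, and the resulting set is described in \cite{BC}. If the dimension is allowed to depend on the number, every weak Perron number occurs: this is a theorem of Blanc and van Santen \cite{BvS}, which rests on Lind's theorem \cite{Lin}. In a fixed dimension $m\geq 3$, much less is known. Transcendental values exist \cite{BDJ,BDJK}, whereas polynomial automorphisms of $\mathbb{A}^3$ only give algebraic numbers of degree at most $6$ \cite{DaF}.

For an algebraic integer $\lambda>1$, let $\rho(\lambda)$ be the largest modulus of its other conjugates, with $\rho(\lambda)=0$ if $\lambda\in\Z$. Thus $\lambda$ is \emph{Perron} if $\rho(\lambda)<\lambda$, and \emph{weak Perron} if $\rho(\lambda)\leq\lambda$. We say that $f$ has \emph{recurrent degrees} if the sequence $\deg(f^n)$ satisfies a linear recurrence with constant coefficients. This holds for instance if $f$ becomes algebraically stable on a smooth blow-up of $\p^m$. If $f\in\Bir(\p^3)$ and $f^{-1}$ have recurrent degrees, then $\lambda=\lambda_1(f)$ and $\mu=\lambda_2(f)$ are algebraic integers, and
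\begin{equation}\label{eq:nec}
\mu\leq\lambda^2,\qquad \lambda\leq\mu^2,\qquad \rho(\lambda)^2\leq\mu,\qquad \rho(\mu)^2\leq\lambda .
\end{equation}
The first two inequalities express log-concavity. The last two are due to Truong \cite{Tru} and to Dang and Favre \cite{DaF}, see Proposition~\ref{Prop:Nec}; they are the analogue in dimension $3$ of the Pisot--Salem condition.

We prove two converse statements. The first one says that, up to powers and to the cases of equality, there is no constraint other than \eqref{eq:nec}, even in the inertia group of a cubic surface.

\begin{theo}\label{ThmPair}
Let $\lambda,\mu>1$ be real algebraic integers such that
\[\mu<\lambda^2,\qquad \lambda<\mu^2,\qquad \rho(\lambda)^2<\mu,\qquad \rho(\mu)^2<\lambda .\]
For every sufficiently large integer $k$ there exists $f\in\Bir(\p^3)$, defined over $\Q$, such that $f$ and $f^{-1}$ have recurrent degrees and
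\[\lambda_1(f)=\lambda^k,\qquad\lambda_2(f)=\mu^k.\]
Moreover, for any smooth cubic surface $S\subset\p^3$, the map $f$ is conjugate to an element of $\Ine(S)$.
\end{theo}

The second one concerns $\lambda_1$ alone. It needs no power as soon as $\lambda$ exceeds its conjugates by a factor which is polynomial in its degree.

\begin{theo}\label{ThmOne}
Let $\lambda$ be a real root of a monic polynomial of $\Z[X]$ of degree $N\geq2$, and let $\rho\geq1$ be a bound for the moduli of the $N-1$ other roots. If
\[\lambda\geq 10^5N^8\rho,\]
then $\lambda$ is the dynamical degree of a birational map of $\p^3$, and also of a dominant rational self-map of $\p^2$. Both maps are defined over $\Q$ and have recurrent degrees.
\end{theo}

\begin{coro}\label{CoroPerron}
For a real number $\lambda>1$, the following are equivalent:
\begin{enumerate}
\item $\lambda$ is a weak Perron number;
\item a power of $\lambda$ is the dynamical degree of an element of $\Bir(\p^3)$ with recurrent degrees;
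\item a power of $\lambda$ is the dynamical degree of a dominant rational self-map of $\p^2$ with recurrent degrees.
\end{enumerate}
If $\lambda$ is Perron, every sufficiently large power can be used in $(2)$ and $(3)$.
\end{coro}
In both $(2)$ and $(3)$, the dimension is the smallest possible. One can also keep the number itself, at the cost of a dimension which grows only logarithmically with its degree when the gap is fixed.

\begin{coro}\label{CoroDim}
Let $\lambda$ be a Perron number of degree $N\geq2$, let $\rho=\max(1,\rho(\lambda))$ and let $k=\lceil \log(10^5N^8)/\log(\lambda/\rho)\rceil$. Then $\lambda$ is the dynamical degree of an element of $\Bir(\p^{3k})$.
\end{coro}

We do not treat the cases of equality in \eqref{eq:nec}, and we do not determine all the Perron numbers that occur in $\p^3$ without taking a power.

Our maps are explicit products of triangular maps and of one linear involution. The triangular maps contract planes onto points with arbitrarily prescribed orders, and the way these points lie on the planes encodes a weighted graph. We compute the degrees by counting zeros and poles along the orbits of the contracted surfaces. This way of counting is due to Halburd \cite{Hal}; see \cite{Tak} for a treatment in higher dimension. We then choose the graph so as to obtain a given recurrence.

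\section{Reminders}
Let $\varphi$ be a dominant rational self-map of $\p^m$. Each irreducible hypersurface $\Gamma\subset\p^m$ defines a valuation $v_\Gamma(g)=\mathrm{ord}_\Gamma(g\circ\varphi)$ of $\C(\p^m)$; we call these the \emph{valuations of $\varphi$}. For non-zero rational functions $g,g_0,\dots,g_m$ we have
\begin{equation}\label{eq:prod}
\sum_\Gamma \deg(\Gamma)\, v_\Gamma(g)=0,
\end{equation}
\begin{equation}\label{eq:height}
\deg\big((g_0:\dots:g_m)\circ\varphi\big)=\sum_\Gamma\deg(\Gamma)\max_i\big(-v_\Gamma(g_i)\big).
\end{equation}
We say that $v_\Gamma$ is \emph{free} if $\Gamma$ is not contracted by $\varphi$. In this case $v_\Gamma$ is a positive multiple of the order along the hypersurface $\varphi(\Gamma)$, and is equal to this order if $\varphi$ is birational.

The second dynamical degree of any dominant map satisfies $\lambda_2(f)\leq\lambda_1(f)^2$. By \cite[Theorem 1]{DaF}, if this inequality is strict, there is $c>0$ such that
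\begin{equation}\label{eq:DF}
\deg(f^n)=c\,\lambda_1(f)^n+O(\theta^n)\quad\text{whenever }\sqrt{\lambda_2(f)}<\theta<\lambda_1(f).
\end{equation}
The case of surfaces is in \cite{BFJ}. Applied to $f$ and $f^{-1}$, the following consequence gives \eqref{eq:nec}.

\begin{prop}\label{Prop:Nec}
If $f$ has recurrent degrees, then $\lambda_1(f)$ is an algebraic integer, and its other conjugates have modulus at most $\sqrt{\lambda_2(f)}\leq\lambda_1(f)$.
\end{prop}
\begin{proof}
The series $\sum\deg(f^n)t^n$ is rational and has positive integral coefficients. By Fatou's lemma, the inverses of its poles form a Galois-stable set of algebraic integers. By Pringsheim's theorem, this set contains $\lambda_1(f)$. Its other elements have modulus at most $\lambda_1(f)$, which suffices if $\lambda_2(f)=\lambda_1(f)^2$. Otherwise, we conclude with \eqref{eq:DF}.
\end{proof}

\begin{lemm}\label{Lem:Ine}
Let $f\in\Bir(\p^3)$ be defined at a point $P$, with $f(P)=P$ and $df_P=\mathrm{id}$. For any smooth cubic surface $S$, the map $f$ is conjugate to an element of $\Ine(S)$.
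\end{lemm}
\begin{proof}
The lift of $f$ to the blow-up of $P$ fixes the exceptional divisor pointwise, and this divisor is a plane in an affine chart of the blow-up. It remains to send $S$ onto a plane by a Cremona transformation. Choose skew lines $\ell_1,\ell_2\subset S$. A general point of $\p^3$ lies on a unique line meeting both, and this line meets $S$ in one further point. Hence $\p^3$ is birational to $\ell_1\times\ell_2\times\p^1$, in such a way that $S$ becomes a rational section over $\ell_1\times\ell_2$. A change of coordinate on the generic fibre makes this section constant.
\end{proof}

\section{Examples}
We use coordinates $(x_0:x:y:z)$ on $\p^3$, and write maps in the chart $x_0=1$. We denote by $L$ the linear involution $(x_0:x:y:z)\mapsto(z:y:x:x_0)$, so that
\[L(x,y,z)=(y/z,\ x/z,\ 1/z).\]
If $u\in\Q(x)$ vanishes at infinity, $\deg u$ is its number of poles, counted with multiplicity; in particular $\deg 0=0$.

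\begin{defi}\label{Def:Adm}
Let $\nu\in\{1,2\}$, let $B_1,\dots,B_\nu$ be positive integers, and let $p\not=0$, $q$, $u_1,\dots,u_\nu$ be elements of $\Q(x)$ that vanish at infinity. The birational map
\[T(x,y,z)=\Big(x,\ y+p(x),\ z+q(x)+\sum_{e=1}^{\nu}\pm\big(y-u_e(x)\big)^{-B_e}\Big)\]
is \emph{admissible} if the following hold:
\begin{enumerate}
\item $p$ and $q$ have the same poles, which lie in $\Q^*$, and for each pole $\xi$ there is $\beta(\xi)\in\Q^*$ such that $p-\beta(\xi)q$ is regular at $\xi$;
\item the poles of the $u_e$ are poles of $p$, and if $\nu=2$ then $u_1-u_2$ has no zero in $\C$.
\end{enumerate}
The \emph{poles of $T$} are those of $p$. We write $a(\xi)$ for the order of the pole of $p$ at $\xi$, with $a(\xi)=0$ if there is none. A number $\xi\in\C$ is \emph{safe} for $T$ if $u_1(\xi)=0$ and $a(\xi)<B_1$. Finally, we set
\[E(T)=1+\deg p+\sum_e B_e(1+\deg u_e).\]
\end{defi}

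\begin{lemm}\label{Lem:Tangent}
An admissible map fixes the general point of the plane at infinity. If $T_0,\dots,T_{r-1}$ are admissible and $r$ is even, then $LT_{r-1}\cdots LT_0$ satisfies the hypothesis of Lemma~\ref{Lem:Ine} at $P=(0:1:1:0)$.
\end{lemm}
\begin{proof}
Near $P$, use the coordinates $1/x$, $y/x$, $z/x$. The functions $p$, $q$ and $(y-u_e)^{-B_e}$ are multiples of $1/x$ in the local ring of $P$. An admissible map thus changes the coordinates by multiples of $(1/x)^2$. It remains to observe that $L(P)=P$ and $L^2=1$.
\end{proof}

A valuation $v$ is \emph{attached to} $\xi\in\C$ if $v(x-\xi)$, $v(y)$, $v(z)$ are positive and if, when $\xi\not=0$, we also have $v(y)=v(x-\xi)$. For $\varphi\in\Bir(\p^3)$ we write
\[w_\varphi(\xi)=\sum\deg(\Gamma)\,v_\Gamma(x-\xi),\]
where the sum runs over the valuations of $\varphi$ attached to $\xi$. All our degree computations come from the next statement.

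\begin{prop}\label{Prop:Degree}
Let $T$ be admissible, and let $\varphi\in\Bir(\p^3)$ be a map of degree $d$ each of whose valuations is free or attached to a number which is safe for $T$. Put $\varphi'=LT\varphi$. Then each valuation of $\varphi'$ is free, attached to $0$, or attached to $\beta(\xi)$ for some pole $\xi$ of $T$. Moreover,
\[\deg\varphi'=E(T)\,d-\sum_{\xi}a(\xi)w_\varphi(\xi),\]
\[w_{\varphi'}(\eta)=\sum_{\beta(\xi)=\eta}a(\xi)\big(d-w_\varphi(\xi)\big)\quad\text{for }\eta\not=0.\]
\end{prop}
\begin{proof}
Write $T=(x,Y,Z)$, so that $LT=(Y/Z,\,x/Z,\,1/Z)$. Let $v$ and $v'$ be the valuations of $\varphi$ and $\varphi'$ given by the same $\Gamma$. By \eqref{eq:height}, we have $\deg\varphi'=\sum\deg(\Gamma)h(v_\Gamma)$, where
\[h(v)=\max\big(0,-v(x),-v(Y),-v(Z)\big).\]
There are five cases.

1. \emph{$v$ is the order along the plane at infinity.} Then $h(v)=1$, and $v'$ is free by Lemma~\ref{Lem:Tangent}.

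2. \emph{$v$ is the order along the plane $x=\xi$, where $\xi$ is a pole of $T$.} The terms $(y-u_e)^{-B_e}$ have no pole along this plane, so $v(Y)=v(Z)=-a(\xi)$ and $h(v)=a(\xi)$. The function $Y-\beta(\xi)Z$ restricts on the plane to the sum of $-\beta(\xi)z$ and of a function of $y$, so it has valuation $0$. Since $\xi\not=0$, the three functions $Y/Z-\beta(\xi)$, $x/Z$ and $1/Z$ have valuation $a(\xi)$. Thus $v'$ is attached to $\beta(\xi)$, and $v'(x-\beta(\xi))=a(\xi)$.

3. \emph{$v$ is the order along the surface $y=u_e(x)$.} Then $v(Z)=-B_e$ and $v(x),v(Y)\geq0$. Hence $h(v)=B_e\,v(y-u_e)$, and $v'$ is attached to $0$.

4. \emph{$v$ is any other free valuation.} Outside the surfaces of the first three cases, $T$ is an open immersion into $\mathbb{A}^3$. Hence $h(v)=0$, and $v'$ is free.

5. \emph{$v$ is attached to a safe number $\xi$.} As $u_1(\xi)=0$, we have $v(y-u_1)>0$, and $v(y-u_1)\geq v(x-\xi)$ if $\xi\not=0$. Since $a(0)=0$ and $a(\xi)<B_1$, it follows that
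\[B_1\,v(y-u_1)>a(\xi)\,v(x-\xi)\geq\max\big(0,-v(p),-v(q)\big).\]
If $\nu=2$, then $u_2$ does not vanish at $\xi$, so $v(y-u_2)\leq0$. Therefore $v(Z)=-B_1\,v(y-u_1)$, and this is smaller than $v(Y)$, $v(x)$ and $0$. Hence $h(v)=B_1\,v(y-u_1)$, and $v'$ is attached to $0$.

This proves the first assertion. We now count, weighting each $\Gamma$ by its degree. Formula \eqref{eq:height} for $(1:x:y:z)$ shows that case 1 has total weight $d$. For a pole $\xi$ of $T$, formula \eqref{eq:prod} shows then that the zeros of $x-\xi$, with their multiplicities, have total weight $d$. They come from cases 2 and 5, so case 2 has total weight $d-w_\varphi(\xi)$ for this pole. This gives the formula for $w_{\varphi'}$.

The poles of $y-u_e$ come from case 1, and from the zeros of the functions $x-\xi$, where $\xi$ is a pole of $u_e$. At these zeros we have $v(y)\geq0$, so no cancellation occurs, and the poles of $y-u_e$ have total weight $(1+\deg u_e)d$. The same holds for its zeros, which come from case 3 and, if $e=1$, from case 5. Summing the values of $h$, we find
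\[\deg\varphi'=d+\sum_\xi a(\xi)\big(d-w_\varphi(\xi)\big)+\sum_eB_e(1+\deg u_e)\,d .\qedhere\]
\end{proof}

\begin{exem}
Let $T=\big(x,\ y+(x-1)^{-3},\ z+(x-1)^{-3}+y^{-4}\big)$ and $f=LT$. The numbers $0$ and $1=\beta(1)$ are safe, so $d_n=\deg (f^n)$ and $w_n=w_{f^n}(1)$ satisfy $d_{n+1}=8d_n-3w_n$ and $w_{n+1}=3(d_n-w_n)$. The degrees are $1,8,55,395,\dots$, and $\lambda_1(f)=(5+\sqrt{85})/2$, which is neither Pisot nor Salem.
\end{exem}

Freezing the variable $z$ gives a non-invertible version in the plane.

\begin{lemm}\label{Lem:Plane}
Let $T=(x,\,y+p,\,z+q+y^{-B})$ be admissible, and assume that $\beta(\xi)$ is safe for every pole $\xi$. Put $Y=y+p(x)$ and $Z=1+q(x)+y^{-B}$. Then $\bar f(x,y)=(Y/Z,\,x/Z)$ is a dominant rational self-map of $\p^2$, and $\deg(\bar f^n)=\deg((LT)^n)$ for every $n\geq0$.
\end{lemm}
\begin{proof}
We have $\bar f=(Z:Y:x)$. Consider an irreducible affine curve, distinct from the line $y=0$ and from the lines $x=\xi$, where $\xi$ is a pole. The functions $x,Y,Z$ are regular at its general point, and $x,Y$ do not both vanish on it. We claim that this curve is not contracted. If $x$ is constant on it, then $Y/Z$ is a non-constant function of $y$. Otherwise, a contraction would give constants $k_1,k_2$ with $Y=k_1x$ and $Z=k_2x$ on the curve. This yields $1+q+(k_1x-p)^{-B}=k_2x$, which is impossible at a pole of $p$. In particular, $\bar f$ is dominant.

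We now follow the proof of Proposition~\ref{Prop:Degree} for $\varphi=\bar f^n$, forgetting $z$ and taking $h(v)=\max(-v(x),-v(Y),-v(Z))$. Case 4 has just been settled. In case 1, the line at infinity is fixed pointwise. In case 2, the function $Y-\beta(\xi)Z$ restricts to $y-\beta(\xi)y^{-B}$ plus a constant, so it still has valuation $0$. Cases 3 and 5 are unchanged. A free valuation may now be $m$ times the order along a curve. In the counting we then give $\Gamma$ the weight $m\deg(\Gamma)$, and we obtain the same two recursions as for $LT$.
\end{proof}

\section{Weighted graphs with a prescribed recurrence}
A \emph{graph of period $r$} is a finite set $J=\bigsqcup_{n\in\Z/r\Z}J_n$, together with weights $a\colon J\to\Z_{>0}$ and a map $\beta\colon J\to J$ such that $\beta(J_n)\subset J_{n+1}$. The elements of $J_n$ are the vertices of \emph{level} $n$. Given integers $(E_n)_{n\in\Z/r\Z}$, we define integers $d_n$ and functions $w_n\colon J_n\to\Z$ by $d_0=1$, $w_0=0$ and
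\begin{equation}\label{eq:system}
\begin{aligned}
d_{n+1}&=E_nd_n-\sum_{j\in J_n}a(j)w_n(j),\\
w_{n+1}(i)&=\sum_{\beta(j)=i}a(j)\big(d_n-w_n(j)\big).
\end{aligned}
\end{equation}
We put $d_n=0$ for $n<0$.

\begin{prop}\label{Prop:Graph}
Let $r,M\geq1$ be integers and let $C=30rM^3$. For $n\in\Z/r\Z$ and $1\leq m\leq M$, let $K_n$, $A_n$ and $b_{n,m}$ be integers such that
\begin{equation}\label{eq:bounds}
K_n\geq C,\qquad A_n\geq 2CK_n,\qquad |b_{n,m}|\leq 4K_{n-m}K_{n-m+1}\cdots K_n .
\end{equation}
There is a graph of period $r$, with at most $C$ vertices, such that:
\begin{enumerate}
\item the sum of the weights on $J_n$ is $A_n$;
\item every vertex of $J_n\cap\beta(J)$ has weight $<2K_n$;
\item for any choice of the $E_n$, and any $n\geq1$,
\begin{equation}\label{eq:rec}
d_{n+1}=(E_n-K_n)d_n+K_n(E_{n-1}-A_{n-1})d_{n-1}+\sum_{m=1}^Mb_{n,m}d_{n-m}.
\end{equation}
\end{enumerate}
\end{prop}
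\begin{proof}
The graph will consist of a cycle of vertices $o_n\in J_n$ of weight $K_n$, and of disjoint \emph{chains} $j_0\mapsto j_1\mapsto\cdots\mapsto j_m$, the last vertex of each chain being sent to the cycle.

Assume that such a graph satisfies $(1)$. Summing the second equation of \eqref{eq:system} and comparing with the first, we find $\sum_j w_n(j)=d_n-(E_{n-1}-A_{n-1})d_{n-1}$ for $n\geq1$. Hence
\[d_{n+1}=(E_n-K_n)d_n+K_n(E_{n-1}-A_{n-1})d_{n-1}-\sum_{j\in J_n}\big(a(j)-K_n\big)w_n(j).\]
The cycle does not contribute to the last sum. If $j_l$ is a vertex of level $n$ in a chain with weights $a_0,a_1,\dots$, induction on $l$ gives
\[w_n(j_l)=-\sum_{i<l}(-1)^{l-i}a_i\cdots a_{l-1}\,d_{n-(l-i)} .\]
Let $Q_{n,m}$ be the sum of the terms
\begin{equation}\label{eq:term}
a_i\cdots a_{l-1}\,(a_l-K_n),
\end{equation}
over all chains and all pairs $(i,l)$ such that $l-i=m$ and $j_l$ has level $n$. We have to arrange that $Q_{n,m}=(-1)^mb_{n,m}$ for $1\leq m\leq M$, using chains with at most $M+1$ vertices.

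Fix $(n,m)$. Let $a_0,\dots,a_{m-1}$ be weights at the levels $n-m,\dots,n-1$ such that, for some index $i_0$,
\[a_i=1\ \text{ for } i<i_0,\qquad 1\leq a_{i_0}\leq K_{n-m+i_0},\qquad a_i=K_{n-m+i}\ \text{ for } i>i_0 .\]
For an integer $\varepsilon$ with $|\varepsilon|<K_n$, we call \emph{block} the union of two chains ending at level $n$, with weights
\[(a_0,a_1,\dots,a_{m-1},K_n+\varepsilon)\quad\text{and}\quad(a_1,\dots,a_{m-1},K_n-\varepsilon).\]
The terms \eqref{eq:term} that end at the two last vertices cancel in pairs, except one, which adds $a_0\cdots a_{m-1}\varepsilon$ to $Q_{n,m}$. We call the terms that end at other vertices \emph{errors}. An error vanishes if $l>i_0$, and has $a_i\cdots a_{l-1}=1$ if $l\leq i_0$. It thus contributes to some $Q_{n',m'}$ with $m'<m$, and has absolute value less than $K_{n'}$.

We claim that any integer $c$ with $|c|\leq5K_{n-m}\cdots K_n$ can be added to $Q_{n,m}$ with at most $m+6$ blocks. Put $\Pi_0=1$ and $\Pi_l=K_{n-l}\cdots K_{n-1}$, and expand
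\[|c|=\sum_{l=0}^m\gamma_l\Pi_l,\qquad 0\leq\gamma_l<K_{n-l-1}\ \text{ for } l<m,\qquad 0\leq\gamma_m\leq5K_n .\]
A non-zero term with $l<m$ needs one block, with $i_0=m-l-1$, $a_{i_0}=\gamma_l$ and $\varepsilon=\pm1$. Since $\gamma_m\leq6(K_n-1)$, the last term needs at most six blocks with $a_0\cdots a_{m-1}=\Pi_m$. This proves the claim.

We now adjust the $Q_{n,m}$ for $m=M,M-1,\dots,1$ successively. This uses at most $rM(M+6)(2M+1)\leq21rM^3$ vertices. Each vertex is the end of at most one term of a given $Q_{n,m}$, so the errors already present in $Q_{n,m}$ add up to at most $CK_n\leq K_{n-1}K_n$ in absolute value. The claim therefore applies at each step.

At this stage there are at most $C-r$ vertices, and those of level $n$ have weight $<2K_n$. The sum of the weights of level $n$ is thus less than $A_n$. We obtain $(1)$ by adding at each level a chain with a single vertex of suitable weight. These new vertices are not in $\beta(J)$ and give no term \eqref{eq:term}.
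\end{proof}

\section{The first dynamical degree}
With period $1$, we can prescribe the whole sequence of degrees.

\begin{prop}\label{Prop:Series}
Let $N\geq2$, $K$ and $c_1,\dots,c_N$ be integers such that $K\geq30N^3$, $c_1\geq61N^3K$, and $|c_n|\leq K^n$ for $n\geq2$. There is a birational map $f$ of $\p^3$, defined over $\Q$, such that
\[\sum_{n\geq0}\deg(f^n)\,t^n=\frac{1+Kt}{1-c_1t-\dots-c_Nt^N},\]
and there is a dominant rational self-map of $\p^2$ with the same properties.
\end{prop}
\begin{proof}
Apply Proposition~\ref{Prop:Graph} with $r=1$, $M=N$, $A=c_1-K-1$ and
\[b_1=c_2-K(2K+1),\qquad b_m=c_{m+1}\ \ (1<m<N),\qquad b_N=0 ;\]
these satisfy \eqref{eq:bounds}. Identify the graph $J$ with a subset of $\Q^*$, and put $f=LT$, where
\[T=\Big(x,\quad y+\sum_{\xi\in J}\frac1{(x-\xi)^{a(\xi)}},\quad z+\sum_{\xi\in J}\frac{1}{\beta(\xi)(x-\xi)^{a(\xi)}}+\frac1{y^{2K}}\Big).\]
The map $T$ is admissible, with $E(T)=1+A+2K=c_1+K$. The number $0$ and the elements of $\beta(J)$ are safe. By induction, Proposition~\ref{Prop:Degree} applies to every $\varphi=f^n$, and $d_n=\deg(f^n)$ is given by \eqref{eq:system}. Hence $d_0=1$ and $d_1=c_1+K$, and \eqref{eq:rec} reads $d_{n+1}=c_1d_n+\dots+c_Nd_{n+1-N}$ for $n\geq1$. The map of $\p^2$ is given by Lemma~\ref{Lem:Plane}.
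\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmOne}]
Write the polynomial as $X^N-c_1X^{N-1}-\dots-c_N$, and let $K=\lceil N\sqrt{\lambda\rho}\,\rceil$. Then $K\geq30N^3$, and $|c_n|\leq N^n\lambda\rho^{n-1}\leq K^n$ for $n\geq2$. Furthermore,
\[61N^3K\leq122N^4\sqrt{\lambda\rho}\leq\lambda/2\leq\lambda-N\rho\leq c_1 .\]
So Proposition~\ref{Prop:Series} applies, and the pole of smallest modulus of the series is $1/\lambda$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{CoroPerron} and \ref{CoroDim}]
If $\lambda>1$ is Perron and $k$ is large, Theorem~\ref{ThmOne} applies to the minimal polynomial of $\lambda^k$, multiplied by $X$ if $\lambda\in\Z$. Every weak Perron number has a power which is Perron \cite{Boy}. Hence $(1)$ implies $(2)$ and $(3)$. The converses follow from Proposition~\ref{Prop:Nec}.

For Corollary~\ref{CoroDim}, take $f\in\Bir(\p^3)$ with $\lambda_1(f)=\lambda^k$. The map
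\[(P_1,\dots,P_k)\dasharrow(P_2,\dots,P_k,f(P_1))\]
of the rational variety $(\p^3)^k$ has $k$-th iterate $f\times\dots\times f$, so its dynamical degree is $\lambda$.
\end{proof}

\section{The two dynamical degrees}
To prove Theorem~\ref{ThmPair}, we put one graph in $f$ and another one in $f^{-1}$. We use a long period, so as to reach the exponent $2$ in the last two inequalities of \eqref{eq:nec}. The following lemma provides one factor of $f$.

\begin{lemm}\label{Lem:TwoSided}
Let $\Xi\subset\Q$ be finite, and let $I,I'\subset\Xi\setminus\{0\}$ be disjoint and non-empty. Let $a\colon I\cup I'\to\Z_{>0}$ and $\beta\colon I\cup I'\to\Q^*$ be maps, and let $B,B'$ be positive integers. Denote by $A$ and $A'$ the sums of $a$ over $I$ and $I'$, and assume that $A\geq|\Xi|$. There is a map $T$ such that:
\begin{enumerate}
\item $T$ and $T^{-1}$ are admissible, with set of poles $I\cup I'$ and with the given $a$ and $\beta$;
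\item every $\xi\in\Xi\setminus I'$ with $a(\xi)<B$ is safe for $T$, and every $\xi\in\Xi\setminus I$ with $a(\xi)<B'$ is safe for $T^{-1}$;
\item we have
\begin{align*}
E(T)&=A+B+(1+A')(1+B'),\\
E(T^{-1})&=(1+B)(1+A+A')+B'(1+A).
\end{align*}
\end{enumerate}
\end{lemm}
\begin{proof}
The functions
\[\psi=\frac{\prod_{\xi\in\Xi\setminus I}(x-\xi)}{\prod_{\xi\in I}(x-\xi)^{a(\xi)}},\qquad\psi'=\frac1{\prod_{\xi\in I'}(x-\xi)^{a(\xi)}},\qquad p=\psi+\psi'\]
vanish at infinity, and have degrees $A$, $A'$ and $A+A'$. Let $q$ be the sum, over $\xi\in I\cup I'$, of the principal part of $p$ at $\xi$ divided by $\beta(\xi)$. We take
\begin{align*}
T&=\big(x,\ y+p,\ z+q+y^{-B}+(y+\psi')^{-B'}\big),\\
T^{-1}&=\big(x,\ y-p,\ z-q-(y-\psi)^{-B'}-(y-p)^{-B}\big).
\end{align*}
For $T$ we have $(u_1,u_2)=(0,-\psi')$, and for $T^{-1}$ we have $(u_1,u_2)=(\psi,p)$. In both cases $u_1-u_2=\pm\psi'$ has no zero in $\C$. Since $\psi$ vanishes on $\Xi\setminus I$, the three assertions follow from Definition~\ref{Def:Adm}.
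\end{proof}

We fix $\lambda$ and $\mu$ as in Theorem~\ref{ThmPair}, and let $N$ be the larger of their degrees. Since $\mu^2/\lambda$ and $\lambda^2/\mu$ are $>1$, we can choose an integer $s\geq3$ such that
\begin{equation}\label{eq:s}
(\lambda^2/\mu)^4<(\mu^2/\lambda)^{2s-2},\qquad(\mu^2/\lambda)^4<(\lambda^2/\mu)^{2s-2}.
\end{equation}
Put $r=2s$, $M=Nr$ and $C=30rM^3$. None of these depends on $k$.

Let $E^+(R)$ and $E^-(R)$ be the values of $E(T)$ and $E(T^{-1})$ in Lemma~\ref{Lem:TwoSided} for
\begin{equation}\label{eq:ABs}
A=18C^2R^2,\qquad B=18CR^2,\qquad A'=2CR,\qquad B'=2R .
\end{equation}
They are polynomials in $R$, of degrees $2$ and $4$. To an ordered pair $(R_1,R_2)$ of positive integers we associate the following data, indexed by $n\in\Z/r\Z$:
\begin{equation}\label{eq:data}
(K_n,E_n)=\begin{cases}(9CR_1^2,\ E^+(R_1))&\text{if }-1\leq n\leq s-2,\\ (R_2,\ E^-(R_2))&\text{if }s-1\leq n\leq2s-2,\end{cases}
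\end{equation}
\[A_n=2CK_n,\qquad F_n=E_n-K_n,\qquad D_n=E_n-A_n .\]
We call the two ranges of levels the first and the second half. We have $K_n\leq F_n$ for all $n$. In the first half, $E_n=O(K_n)$ and
\begin{equation}\label{eq:D}
D_n=18CR_1^2+(1+2CR_1)(1+2R_1)\leq3K_n .
\end{equation}

Define $g_r=0$, $g_{r-1}=1$ and
\begin{equation}\label{eq:g}
g_{n-1}=F_ng_n+D_nK_{n+1}g_{n+1}\qquad(0\leq n\leq r-1).
\end{equation}
Since $K_{n+1}g_{n+1}\leq F_{n+1}g_{n+1}\leq g_n$, we have
\begin{equation}\label{eq:ratio}
g_{n-1}\leq2E_ng_n .
\end{equation}
The number $g_{-1}$ is the sum of the products obtained from $F_0\cdots F_{r-1}$ by replacing some disjoint pairs $F_nF_{n+1}$ with $D_nK_{n+1}$. Here $F_n$, $D_n$, $K_n$ are polynomials with non-negative coefficients in the same variable $R_1$ or $R_2$, and the degrees of $D_n$ and $K_n$ do not exceed that of $F_n$. Every monomial of $g_{-1}$ thus divides $R_1^{2s}R_2^{4s}$, and this monomial occurs with a coefficient $\kappa>0$. We now choose
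\[R_1=\big\lfloor(\kappa^{-1}\mu^{2k}\lambda^{-k})^{1/(6s)}\big\rfloor,\qquad R_2=\big\lfloor(\kappa^{-1}\lambda^{2k}\mu^{-k})^{1/(6s)}\big\rfloor .\]
Both tend to infinity with $k$. Writing $K_*=K_0\cdots K_{r-1}$, we get
\begin{equation}\label{eq:asymp}
g_{-1}\sim\kappa R_1^{2s}R_2^{4s}\sim\lambda^k,\qquad K_*\asymp R_1^{2s}R_2^{s}\asymp\mu^{k/2}.
\end{equation}
Note that exchanging $\lambda$ and $\mu$ exchanges $R_1$ and $R_2$.

\begin{lemm}\label{Lem:Digits}
For $k$ large, there are integers $b_{n,m}$ satisfying \eqref{eq:bounds} with the following property. If $(d_n)$ satisfies \eqref{eq:rec}, then $\delta_i=d_{ir}$ satisfies, for large $i$, the linear recurrence whose characteristic polynomial is the minimal polynomial of $\lambda^k$.
\end{lemm}
\begin{proof}
Write this polynomial as $X^{N_1}-c_1X^{N_1-1}-\dots-c_{N_1}$, with $N_1\leq N$. Since $\rho(\lambda)<\sqrt\mu<\lambda$, we have $c_1\sim\lambda^k$ and $c_{j+1}=O(\lambda^k\rho(\lambda)^{kj})$ for $j\geq 1$. Put $\gamma_0=c_1-g_{-1}$, and $\gamma_j=c_{j+1}$ for $1\leq j<N_1$. By \eqref{eq:asymp},
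\begin{equation}\label{eq:gamma}
\gamma_j=o(\lambda^kK_*^{\,j})\qquad(0\leq j<N_1).
\end{equation}
Divide $\gamma_j$ by $g_1$, the remainder by $g_2$, and so on until $g_{r-1}=1$. This gives
\[\gamma_j=\sum_{n=1}^{r-1}b_{n,n+jr}\,g_n,\]
where $b_{1,1+jr}=\lfloor\gamma_j/g_1\rfloor$, and $0\leq b_{n,n+jr}\leq2E_n$ for $n\geq2$ by \eqref{eq:ratio}. We also set $b_{0,1}=-K_0D_{-1}$, and let all other $b_{n,m}$ be zero. Note that $n+jr\leq M$.

Let us check \eqref{eq:bounds}. We have $K_n\geq C$ for $k$ large, and the bound on $b_{0,1}$ follows from \eqref{eq:D}. For $b_{n,n+jr}$, the required bound is $4K_*^{\,j}K_0\cdots K_n$.

If $n=1$, we use $g_1\geq g_{-1}/(4E_0E_1)$. As the levels $0$ and $1$ are in the first half, \eqref{eq:asymp} and \eqref{eq:gamma} give $b_{1,1+jr}=o(K_*^{\,j}K_0K_1)$.

If $n\geq2$ is in the first half (this includes $n=r-1$), then $E_n=O(R_1^2)$ and $K_0K_1\geq R_1^4$.

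If $n$ is in the second half, then $E_n=O(R_2^4)$ and $K_0\cdots K_{s-2}\geq R_1^{2s-2}$, and we have $R_2^4=o(R_1^{2s-2})$ by \eqref{eq:s}.

So \eqref{eq:bounds} holds for $k$ large. With these coefficients, and for $i\geq N_1$, the relation \eqref{eq:rec} becomes $d_{ir+1}=F_0d_{ir}$ and
\[d_{ir+n+1}=F_nd_{ir+n}+K_nD_{n-1}d_{ir+n-1}+\sum_jb_{n,n+jr}\,\delta_{i-j}\qquad(1\leq n\leq r-1).\]
Multiply the equation for $d_{ir+n+1}$ by $g_n$, and sum over $0\leq n\leq r-1$. By \eqref{eq:g}, the terms $d_{ir+1},\dots,d_{ir+r-1}$ disappear, and we are left with
\[\delta_{i+1}=g_{-1}\delta_i+\sum_j\gamma_j\delta_{i-j}=c_1\delta_i+\dots+c_{N_1}\delta_{i+1-N_1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPair}]
Take $k$ large. Let $J$ be the graph given by Proposition~\ref{Prop:Graph} for the data \eqref{eq:data} and the integers of Lemma~\ref{Lem:Digits}. Exchanging $\lambda$ and $\mu$, we obtain in the same way a graph $J'$, for the data $K'_n$, $E'_n$, $A'_n$ associated to $(R_2,R_1)$. We identify $J$ and $J'$ with disjoint subsets of $\Q^*$, and put $\Xi=J\cup J'\cup\{0\}$, so that $|\Xi|\leq2C+1$.

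The involution $n\mapsto\bar n=-3-n$ of $\Z/r\Z$ exchanges the two halves. If $n$ is in the first half, let $T_n$ be the map given by Lemma~\ref{Lem:TwoSided} for
\[(I,I',B,B')=(J_n,\ J'_{\bar n},\ 2K_n,\ 2K'_{\bar n});\]
its numerical data are those of \eqref{eq:ABs}, with $R=R_1$. If $n$ is in the second half, let $T_n$ be the inverse of the map given by that lemma for $(J'_{\bar n},J_n,2K'_{\bar n},2K_n)$; the numerical data are now those of \eqref{eq:ABs} with $R=R_2$. In both cases:
\begin{itemize}
\item $T_n$ is admissible, its set of poles is $J_n\cup J'_{\bar n}$, and $E(T_n)=E_n$;
\item an element of $\Xi$ is safe for $T_n$ if it is not a pole of $T_n$, or if it is a vertex of $J_n$ of weight $<2K_n$.
\end{itemize}
The maps $T'_n=(T_{\bar n})^{-1}$ have the same properties, with the roles of the two graphs exchanged. We define
\[f=LT_{r-1}\cdots LT_1LT_0,\qquad f'=LT'_{r-1}\cdots LT'_1LT'_0 .\]

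Let $\varphi_0=\mathrm{id}$ and $\varphi_{n+1}=LT_n\varphi_n$. We claim that every non-free valuation of $\varphi_n$ is attached to an element of
\[\{0\}\ \cup\ \beta(J_{n-1})\ \cup\ J'_{\bar n+2}.\]
This is clear for $n=0$; assume it for some $n$. Since $r\geq6$, the elements of $J'_{\bar n+2}$ are not poles of $T_n$. Those of $\beta(J_{n-1})$ are vertices of $J_n$ of weight $<2K_n$. All the above numbers are thus safe for $T_n$, and Proposition~\ref{Prop:Degree} applies. It gives the claim for $n+1$, because $\beta(J'_{\bar n})\subset J'_{\bar n+1}$ and $\bar n+1=\overline{n+1}+2$.

In particular, $w_{\varphi_n}$ vanishes on $J'_{\bar n}$. By Proposition~\ref{Prop:Degree}, the degrees $d_n=\deg\varphi_n$ and the restrictions of $w_{\varphi_n}$ to $J_n$ therefore satisfy the system \eqref{eq:system} of the graph $J$. By Lemma~\ref{Lem:Digits}, the positive integers $\deg(f^i)=d_{ir}$ eventually satisfy the recurrence given by the minimal polynomial of $\lambda^k$. Their generating series lies in $\Q(t)$ and is not a polynomial, so its poles are exactly the inverses of the conjugates of $\lambda^k$. Hence $f$ has recurrent degrees and $\lambda_1(f)=\lambda^k$. In the same way, $\lambda_1(f')=\mu^k$.

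Now $Lf^{-1}L=LT'_{r-3}\cdots LT'_{-1}LT'_{-2}$ is obtained from $f'$ by a cyclic permutation of the factors, so it is conjugate to $f'$. Thus $\lambda_2(f)=\lambda_1(f^{-1})=\mu^k$. The degrees of the iterates of $f^{-1}$ are given by the finite linear system \eqref{eq:system} of the graph $J'$, started at level $-2$, so $f^{-1}$ also has recurrent degrees.

Finally, $f$ is defined over $\Q$. Since $r$ is even, Lemmas~\ref{Lem:Tangent} and~\ref{Lem:Ine} show that it is conjugate to an element of $\Ine(S)$, for any smooth cubic surface $S$.
\end{proof}

\end{document}
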